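# Universal limit laws for coalescing random walks on vertex-transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic law of the full coalescence time $\mathsf C$ of random walks on large vertex-transitive graphs, directed or not, with no mixing assumption. Let $\mathsf m$ be the mean meeting time of two walkers and $t_{\rm rel}$ the relaxation time. If the degree is small compared with the number of vertices, the law of $\mathsf C/\mathsf m$ is close to a universal law that depends only on $\theta=\min\{1,\pi^2t_{\rm rel}/(6\mathsf m)\}$. The value $\theta=0$ gives the mean field law, and $\theta=1$ gives Cox's law for the cycle. Intermediate values all occur, and correspond to Brownian motions on a circle that merge through their collision local time. For graphs of linear degree, every limit is a structured coalescent on a finite set. The results extend to the consensus time of the voter model.

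The main step shows that, on the time scale $\mathsf m$, a walk on a vertex-transitive graph can only look like Brownian motion on a circle or a finite Markov chain. This follows from a trace identity and Jordan's theorem on finite linear groups.

## 1. Introduction

Put one particle on each vertex of a finite connected graph $G$. Let the particles perform continuous-time random walks of rate one, merging whenever two of them share a vertex. Write $\mathsf C_p$ for the first time at which at most $p$ particles remain, so that $\mathsf C=\mathsf C_1$ is the *full coalescence time*. Its natural unit is $\mathsf m=\mathsf m(G)$, the mean meeting time of two independent stationary walkers.

Two limit laws for $\mathsf C/\mathsf m$ are classical. Large complete graphs give the *mean field* law, that of

$$\sum_{i\ge2}\mathsf Z_i,\qquad \mathsf Z_i\text{ independent exponentials of rate }\tbinom i2. \tag{1.1}$$

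Cox [6] showed that the tori $(\mathbb Z/N\mathbb Z)^k$ have the same limit when $k\ge2$, and that cycles have a different one.

Aldous and Fill [2, Open Problem 14.12] asked whether (1.1) is the limit for all vertex-transitive graphs with $t_{\rm rel}\ll\mathsf m$. Oliveira [16] proved this with the mixing time in place of $t_{\rm rel}$. Hermon [10] completed the solution by showing that the two conditions are equivalent. Hermon, Li, Yao and Zhang [11] described the early, "big bang" phase under transience-type hypotheses. These results on transitive graphs are sufficient conditions for mean field behavior of reversible walks. They leave the following problem open.

**Problem 1.1.** Find the law of $\mathsf C/\mathsf m$ on an *arbitrary* large vertex-transitive graph. Which limits are possible, and which features of the graph select among them?

### 1.1. Results for sparse transitive graphs

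A *transitive graph* will be a finite, strongly connected, vertex-transitive directed graph with $n\ge2$ vertices and out-degree $d$, without loops or parallel edges. Undirected graphs are a special case. If $Q$ is the generator of the walk, $1/t_{\rm rel}$ denotes the smallest real part of a nonzero eigenvalue of $-Q$. Set

$$\theta(G)=\min\Big\{1,\ \frac{\pi^2\,t_{\rm rel}}{6\,\mathsf m}\Big\}.$$

We now describe the limits. Fix $\theta\in(0,1]$. Let $B^1,B^2,\dots$ be independent Brownian motions on $\mathbb R/\mathbb Z$, with uniform starting points and variance $1/(12\theta)$ per unit time. Their collision local times are

$$\ell^{ij}_t=\lim_{\varepsilon\downarrow0}\frac1{2\varepsilon}\int_0^t\mathbf 1\{\operatorname{dist}(B^i_s,B^j_s)\le\varepsilon\}\,ds .$$

Let $\xi_{ij}$, $i<j$, be mean-one exponentials, independent of each other and of the motions, and put

$$T_{ij}=\inf\{t:\ell^{ij}_t>(1-\theta)\xi_{ij}\}. \tag{1.2}$$

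For $\theta=0$, put $T_{ij}=\xi_{ij}$. Particle $j$ is absorbed by particle $i<j$ at time $T_{ij}$ if both are still present. The absorption times are thus

$$\tau_1=\infty,\qquad \tau_j=\min\{T_{ij}: i<j,\ T_{ij}<\tau_i\}. \tag{1.3}$$

Finally, let $\mathsf C^\theta_p=\inf\{t:\#\{j:\tau_j>t\}\le p\}$. For $\theta=0$ this is Kingman's coalescent, and $\mathsf C^0_1$ has law (1.1). Below, $d_W$ is the $L_1$ Wasserstein distance between laws.

**Theorem 1.1 (Universality for sparse transitive graphs).** *For every $\varepsilon>0$ there is $\delta>0$ such that every transitive graph $G$ with $d\le\delta n$ satisfies*

$$\sup_{p\ge1}\ d_W\big(\mathsf C_p/\mathsf m,\ \mathsf C_p^{\theta(G)}\big)\le\varepsilon .$$

*The map $\theta\mapsto\operatorname{Law}(\mathsf C_1^\theta)$ is continuous and injective on $[0,1]$. Each of its values is the limit law of $\mathsf C/\mathsf m$ along a sequence of undirected transitive graphs of degree four.*

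In particular, $\mathbf E[\mathsf C]=(\mathbf E[\mathsf C_1^{\theta(G)}]+o(1))\,\mathsf m$ as $d/n\to0$. For undirected graphs, $2\mathsf m$ is the sum of the reciprocals of the nonzero eigenvalues of $-Q$, so the spectrum determines the asymptotic law. Rectangular tori already show the whole transition.

**Corollary 1.1.** *Let $G=\mathbb Z/n_1\mathbb Z\times\mathbb Z/n_2\mathbb Z$ with $3\le n_2\le n_1$. If $n_1\to\infty$ and $n_2\ln n_2/n_1\to c\in[0,\infty]$, then $\mathsf C/\mathsf m$ converges in $d_W$ to $\mathsf C_1^\theta$, where $\theta=(1+6c/\pi)^{-1}$.*

Brownian motions that merge through local time are known from one-dimensional models. They are dual to the heat equation with Wright–Fisher noise, which Mueller and Tribe [14] obtained from long-range voter models. Durrett and Restrepo [7] derived a rule of the form (1.2) for two lineages in stepping stone and voter models on $\mathbb Z$. Coming down from infinity is studied in [3, 12], and the tail of the fixation time on the circle in [8]. What Theorem 1.1 adds is that these processes exhaust the possibilities.

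### 1.2. Results for dense graphs and other chains

A finite Markov chain is *transitive* if the permutations that preserve its rates act transitively on the states. All our chains are irreducible. The definitions of $\mathsf C_p$, $\mathsf m$ and $t_{\rm rel}$ extend to them.

Take a transitive chain on a finite set $S$ whose mean meeting time $\theta_S$ is less than $1$. Let $B^1,B^2,\dots$ be independent stationary copies, and put $\ell^{ij}_t=|S|\int_0^t\mathbf 1\{B^i_s=B^j_s\}\,ds$. Formulas (1.2) and (1.3), with $\theta=\theta_S$, define times $\mathsf C^S_p$. This is a structured coalescent [15], in which two particles at the same site merge at rate $|S|/(1-\theta_S)$.

**Theorem 1.2 (Dense transitive graphs).** *Consider transitive graphs with $n\to\infty$ and $\liminf d/n>0$. There are a finite chain $S$ as above and a subsequence along which $\sup_p d_W(\mathsf C_p/\mathsf m,\mathsf C^S_p)\to0$.*

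Theorems 1.1 and 1.2 together cover every sequence of transitive graphs of growing size. The method also shows that the Aldous–Fill condition is exact, with or without reversibility.

**Theorem 1.3 (Mean field criterion).** *For any sequence of finite transitive chains, $\mathsf C/\mathsf m$ converges in law to (1.1) if and only if $t_{\rm rel}/\mathsf m\to0$.*

For reversible chains, sufficiency is the theorem of Oliveira and Hermon. Necessity is then close to Aldous's criterion [1] for exponential hitting times.

### 1.3. Results for the voter model

In the voter model, $x$ adopts the opinion of $y$ at the rate at which the walk jumps from $x$ to $y$. Suppose the initial opinions are i.i.d. with a law $\mu$ that is not a point mass. Let $U_1,U_2,\dots$ be further independent draws from $\mu$, and let $K=\min\{i:U_{i+1}\ne U_1\}$. By duality, the consensus time $\tau_{\rm cons}$ has the law of $\mathsf C_K$, with $K$ independent of the walks [16, Section 1.3]. Since $d_W$ is convex and our bounds are uniform in $p$, we obtain the following.

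**Corollary 1.2.** *In the setting of Theorem 1.1, $d_W(\tau_{\rm cons}/\mathsf m,\mathsf C_K^{\theta(G)})\le\varepsilon$ for every $\mu$. Along the subsequence in Theorem 1.2, $\tau_{\rm cons}/\mathsf m$ converges in $d_W$ to $\mathsf C^S_K$.*

### 1.4. Main proof ideas

When $t_{\rm rel}$ is comparable to $\mathsf m$, walkers do not forget their positions between meetings, and exponential approximation is unavailable. Three questions must be answered instead.

1. *What does one walk look like on the time scale $\mathsf m$?* In this unit of time, the semigroup satisfies $\int_0^\infty(\|P_t\|_{\rm HS}^2-1)\,dt=1$. Hence only symmetry representations of bounded dimension matter, and Jordan's theorem makes them essentially abelian. On a sparse graph, the slow eigenfunctions then behave like characters of a torus. That torus has dimension at most one, because the sum of $|v|^{-2}$ over $\mathbb Z^2\setminus\{0\}$ diverges.

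2. *When do two nearby walkers actually meet?* We know nothing about the local geometry. However, a fraction $1-\theta$ of the integral above concentrates at $t=0$. A Tanaka-type formula shows that this single number determines all the meeting times jointly.

3. *How does one pass from finitely many walkers to $n$?* A concavity inequality shows that $k$ uniformly placed walkers reproduce every $\mathsf C_p/\mathsf m$ up to a mean error $O(k^{-1/4})$, on every transitive chain.

The first step has metric relatives. Benjamini, Finucane and Tessera [4] showed that transitive graphs of large diameter converge to tori. Gelander [9] classified limits of finite homogeneous metric spaces using the theorems of Jordan and Turing, and our use of Jordan's theorem follows that idea. Hermon [10] announces joint work with Benjamini, Tessera and Tointon showing that transitive graphs of fixed degree, with comparable mixing and hitting times, converge to a circle as metric spaces. We need convergence of the walk and its heat kernel, for unbounded degrees and directed edges, and we use none of these results.

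### 1.5. Outline

Section 2 fixes notation and collects two-particle identities. Sections 3, 4 and 5 answer the three questions in order. Section 6 proves the main theorems, and Section 7 contains final remarks.

## 2. Preliminaries

### 2.1. Basic notation

Let $Q$ generate a transitive chain on a set $V$ of size $n$, and let $\Gamma$ be its symmetry group. The stationary law is uniform. Unless starting points are indicated, walks are independent and stationary.

**Notational convention 2.1.** From now on, time is measured in units of $\mathsf m$. Walks have generator $L=\mathsf mQ$, rates $q(x,y)$ and semigroup $P_t=e^{tL}$, and we write $\mathsf C_p$ for what was $\mathsf C_p/\mathsf m$. On a graph, every positive rate equals $\mathsf m/d$. The symbols $\mathsf m$ and $t_{\rm rel}$ keep their original meaning. Limits, $o(1)$ and $O(1)$ refer to a sequence of chains whose index is suppressed.

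The complex space $L^2(V)$ has inner product $\langle f,g\rangle=n^{-1}\sum_x f(x)\overline{g(x)}$. The kernel of $P_t$ is $h_t(x,y)=n\mathbf P_x(X_t=y)$. The Hilbert–Schmidt norm $\|\cdot\|_{\rm HS}$ of an operator is the $L^2(V^2)$ norm of its kernel. The *energy* of $f$ is

$$\mathcal E(f)=-\operatorname{Re}\langle Lf,f\rangle=\frac1{2n}\sum_{x,y}q(x,y)|f(x)-f(y)|^2 .$$

It is the same for $L$ and its adjoint $L^*$.

### 2.2. Two walkers

Let $M$ be the meeting time of two walkers $X,Y$, so that $\mathbf E[M]=1$. Write $F(t)=\mathbf P(M\le t)$. By transitivity, $F$ is unchanged if one of the two walkers starts from a fixed vertex. Define

$$H_t(x,y)=n\,\mathbf P_{x,y}(X_t=Y_t)=\langle h_t(x,\cdot),h_t(y,\cdot)\rangle,\qquad H_t=H_t(x,x),\qquad A_t=\int_0^tH_s\,ds .$$

The average of $H_t(x,y)$ over $V^2$ is $1$.

**Lemma 2.1.**

(a) *$H_t=\|P_t\|_{\rm HS}^2$ is nonincreasing, $H_{t+s}-1\le(H_t-1)(H_s-1)$, and $H_t-1\ge e^{-2t\mathsf m/t_{\rm rel}}$.*

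(b) *$\int_0^\infty(H_t-1)\,dt=1$, and $\mathbf E_{x,y}[M]\le2$ for all $x,y$.*

(c) *$t/A_t\le F(t)\le 2t/A_t$.*

(d) *For $s>0$, $\ \mathbf E[e^{-sM}]=\big(1+s\int_0^\infty e^{-st}(H_t-1)\,dt\big)^{-1}$.*

*Proof.* The number $H_t-1$ is the squared Hilbert–Schmidt norm of the contraction $P_t$ on mean-zero functions. This gives (a).

For (b), put $g(x,y)=\int_0^\infty(H_t(x,y)-1)\,dt$. The generator $L^{(2)}$ of the pair satisfies $L^{(2)}H_t=\partial_tH_t$, and $H_0(x,y)=n\mathbf 1\{x=y\}$. So $L^{(2)}g=1$ off the diagonal, and optional stopping gives $\mathbf E_{x,y}[M]=g(x,x)-g(x,y)$. Averaging yields $g(x,x)=1$. The kernel $g$ is positive semidefinite, so $|g|\le1$.

The random measure $n\mathbf 1\{X_t=Y_t\}\,dt$ has mean $dt$ from stationarity, and mean $H_t\,dt$ from the diagonal. The strong Markov property at $M$ gives $t\le F(t)A_t\le 2t$ and $1/s=\mathbf E[e^{-sM}]\int_0^\infty e^{-st}H_t\,dt$. These are (c) and (d). ∎

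Consequently $H_t\le1+1/t$ and $F(t)\ge t/(1+t)$. Also, $H_t-1$ (for $t\ge1$) and $1-F(t)$ decay exponentially, with universal constants.

Given walks $X^1,\dots,X^k$ and a pair $e=\{i,j\}$, write $M_e=M_{ij}$ for the first meeting time of $X^i$ and $X^j$. The next lemma is the argument of [16, Proposition 4.2].

**Lemma 2.2.** *Let $i\neq j$, and let $\sigma$ be a stopping time for the walks other than $X^j$. Then*

$$\mathbf P(\sigma\le t,\ X^i\text{ and }X^j\text{ meet during }[\sigma,\sigma+s])=\mathbf P(\sigma\le t)F(s).$$

*In particular, distinct pairs $e,e'$ satisfy $\mathbf P(M_e\le t,M_{e'}\le t)\le2F(t)^2$ and $\mathbf P(|M_e-M_{e'}|\le s)\le2F(s)$.*

*Proof.* The position $X^j_\sigma$ is uniform and independent of the other walks, so the strong Markov property gives the identity. Apply it with $\sigma=M_e$ and $j\in e'\setminus e$, and then with $e$ and $e'$ exchanged. ∎

### 2.3. Limit spaces

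A *limit space* is a set $S$ with a Markov process $B$, of one of two kinds:

- a finite set with a transitive chain of mean meeting time $\theta_S<1$ (a single point is allowed);
- the *circle with parameter $\gamma\ge\pi^2/6$*, that is, $S=\{z\in\mathbb C:|z|=1\}$ and $B_t=B_0e^{i\beta_t}$, where $\beta$ is a Brownian motion with variance $2\gamma$ per unit time.

The second kind is the process of Section 1.1 with $\theta=\theta_S:=\pi^2/(6\gamma)$.

Let $h^S_t$ be the transition density with respect to the uniform probability on $S$, and define $H^S_t(z,w)$ and $H^S_t$ from it as before. On the circle,

$$h^S_t(z,w)=\sum_{k\in\mathbb Z}e^{-k^2\gamma t}(z\bar w)^k,\qquad H^S_t=\sum_{k\in\mathbb Z}e^{-2k^2\gamma t}.$$

For both kinds, $\theta_S=\int_0^\infty(H_t^S-1)\,dt$. For finite $S$ this is Lemma 2.1(b), rescaled. We also have

$$\int_0^tH^S_\varepsilon(B^i_s,B^j_s)\,ds\longrightarrow\ell^{ij}_t\qquad(\varepsilon\downarrow0) \tag{2.1}$$

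almost surely, locally uniformly in $t$. On the circle this follows from joint continuity of Brownian local time. Both sides have mean $t$, so the convergence also holds in $L^1$.

## 3. Scaling limits of a single walk

### 3.1. Definition and statement

A sequence of transitive chains *converges to the limit space $S$* if there are maps $b_t:V\to S$, continuous in $t\ge0$, with the following properties.

- **(C1)** The process $(b_t(X_t))_{t\ge0}$ converges in law to the stationary process $B$, in the Skorokhod topology.
- **(C2)** For all $t\ge0$ and $s>0$, we have $h_s(x,y)-h^S_s(b_t(x),b_{t+s}(y))\to0$ in $L^2(V^2)$.
- **(C3)** If $S$ is finite, then $b_t=b$ does not depend on $t$, and $\max_x\sum_{y:\,b(y)\ne b(x)}q(x,y)=O(1)$.

The dependence on $t$ allows a rotating frame, which is needed for directed cycles.

**Theorem 3.1.**

(i) *Transitive chains with $t_{\rm rel}/\mathsf m\to0$ converge to the one-point space.*

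(ii) *Suppose that transitive graphs satisfy $d/n\to0$ and $\mathsf m/t_{\rm rel}\to\gamma<\infty$. Then $\gamma\ge\pi^2/6$, and a subsequence converges to the circle with parameter $\gamma$.*

(iii) *Suppose that transitive graphs satisfy $n\to\infty$ and $\liminf d/n>0$. Then a subsequence converges to a finite limit space.*

For graphs we will use the bound

$$\mathsf m\ge n/16. \tag{3.1}$$

To see it, note that each jump of one walker lands on the other with probability $1/n$. So two rate-one walkers meet by time $t$ with probability at most $(1+2t)/n$, and $\mathsf m\ge(n-1)^2/(4n)$.

### 3.2. Reduction to bounded dimension

**Lemma 3.1.** *Let $0<\eta<1$. There is a subspace $U\subset L^2(V)$ that contains the constants, is invariant under $\Gamma$, $L$ and $L^*$, and satisfies*

$$\dim U\le4\eta^{-6},\qquad \|P_\eta|_{U^\perp}\|\le\eta,\qquad \|P_t|_{U^\perp}\|^2_{\rm HS}\le2\eta\quad(t\ge2\eta).$$

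*Proof.* Split $L^2(V)$ into its isotypic components under $\Gamma$. They are mutually orthogonal and are preserved by $L$ and $L^*$. Since $L^2(V)$ embeds in the regular representation, the component of type $\varrho$ has dimension at most $(\dim\varrho)^2$.

Let $U$ be the sum of the components on which $\|P_\eta\|\ge\eta$. Eigenspaces of $P_\eta^*P_\eta$ are $\Gamma$-invariant, so each such component contributes at least $\eta^2\dim\varrho$ to $H_\eta\le2/\eta$. Hence $\sum\dim\varrho\le2\eta^{-3}$, which bounds $\dim U$. Finally, $\|P_{2\eta}|_{U^\perp}\|_{\rm HS}^2\le\eta^2H_\eta\le2\eta$. ∎

**Lemma 3.2.** *Let $R_t$ be a sequence of contraction semigroups in dimension at most $D$. If the real parts of all eigenvalues of their generators tend to $-\infty$, then $\|R_t\|\to0$ for each $t>0$.*

*Proof.* The nonleading coefficients of the characteristic polynomial of the contraction $R_{t/D}$ tend to zero. By the Cayley–Hamilton theorem, $R_{t/D}^D\to0$. ∎

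*Proof of Theorem 3.1(i).* Apply Lemma 3.2 to the mean-zero functions in $U$. This gives $H_t-1\le2\eta+o(1)$ for $t\ge2\eta$. As $\eta$ is arbitrary, $\|h_t-1\|^2=H_t-1\to0$ for every $t>0$. This is (C2), and the other two conditions are trivial. ∎

### 3.3. Sparse graphs: Proof of Theorem 3.1(ii)

By (3.1), $\mathsf m/d\to\infty$. By Lemma 2.1(a) and (b), $\gamma\ge1/2$. Using monotonicity, pass to a subsequence along which $H_t$ has a limit $H^\infty_t$ for every $t>0$. We will pass to further subsequences freely.

Fix $\eta\in(0,1)$ with $e^{-\gamma\eta}>\eta$, and take $U$ from Lemma 3.1. We use the following classical result.

**Jordan's theorem** [13]. *For every $D$ there is $J(D)$ such that each finite subgroup of $GL_D(\mathbb C)$ has an abelian subgroup of index at most $J(D)$.*

Thus some subgroup $\Gamma_0\le\Gamma$, of index at most $J=J(\eta)$, acts on $U$ by commuting unitary maps. Each $\Gamma_0$-orbit in $V$ has at least $n/J$ points.

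For a homomorphism $\chi$ from $\Gamma_0$ to the unit circle, say that $f$ *has character $\chi$* if $f(gx)=\chi(g)f(x)$ for all $g\in\Gamma_0$ and $x\in V$. Functions with different characters are orthogonal. We have $U=\bigoplus_\chi U_\chi$, where $U_\chi$ consists of the functions in $U$ with character $\chi$. Each $U_\chi$ is invariant under $L$ and $L^*$. We may assume that the number of nonzero blocks, and their dimensions, are constant along the sequence.

Call a sequence of functions *flat* if $|f(x)-f(y)|\to0$ uniformly over edges $(x,y)$. Products of uniformly bounded flat sequences are flat.

**Claim 3.1.**

(a) *If $f$ has a character, then $\sum_yq(x,y)|f(x)-f(y)|^2\le2J\mathcal E(f)$ for every $x$. If also $\mathcal E(f)=O(1)$, then $f$ is flat.*

(b) *If $f$ is flat and $\Gamma_0$-invariant, then $\max_{x,y}|f(x)-f(y)|\to0$.*

(c) *Let $f,f'$ have the same character, unit norm and bounded energy. Then, uniformly on $V$, we have $|f|=1+o(1)$ and $f=cf'+o(1)$ for some numbers $c$ of modulus one.*

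*Proof.* The sum in (a) is constant on orbits and has average $2\mathcal E(f)$, which gives the bound. Flatness follows because every positive rate is $\mathsf m/d\to\infty$.

For (b), note that any two orbits are linked by a chain of at most $J$ orbits, with consecutive ones joined by an edge. For (c), apply (b) to $|f|$, to $|f'|$, and then to $f\overline{f'}$. ∎

**Step 1: each character carries at most one slow mode.** Choose an orthonormal basis $e_1,e_2,\dots$ of $U_\chi$ in which $-L^*$ is upper triangular, with the diagonal ordered by increasing real part. These real parts are $\mathcal E(e_1),\mathcal E(e_2),\dots$. If $\dim U_\chi\geq 2$, then $\mathcal E(e_2)\to\infty$, since otherwise Claim 3.1(c) would contradict $e_1\perp e_2$ along a subsequence.

We may assume that $\mathcal E(e_1)$ converges in $[0,\infty]$. Call $\chi$ *slow* if the limit is finite. If $\chi$ is not slow, then $P_t\to0$ on $U_\chi$ by Lemma 3.2.

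If $\chi$ is slow, $-L$ has exactly one eigenvalue $\mu$ on $U_\chi$ with bounded real part. A corresponding unit eigenfunction $f$ has energy $\operatorname{Re}\mu$, so $f=ce_1+o(1)$. The space $U_\chi\cap e_1^\perp$ is $L$-invariant, and $P_t\to0$ on it by Lemma 3.2. Therefore

$$\|P_t|_{U_\chi}\|_{\rm HS}^2=e^{-2t\operatorname{Re}\mu}+o(1).$$

The trivial character is slow, with $\mu=0$. Let $\chi_1,\dots,\chi_r$ be the other slow characters, with eigenvalues $\mu_j$ and unit eigenfunctions $f_j$. Put $\gamma_j=\lim\operatorname{Re}\mu_j$ and $\omega_j=\operatorname{Im}\mu_j$. The $\omega_j$ may be unbounded. We have shown that

$$H^\infty_t\le1+\sum_{j=1}^re^{-2\gamma_jt}+2\eta\qquad(t\ge2\eta). \tag{3.2}$$

Since $e^{-\gamma\eta}>\eta$, an eigenvalue with real part $\mathsf m/t_{\rm rel}$ eventually cannot occur on $U^\perp$. It must then be one of the $\mu_j$. Hence

$$r\ge1,\qquad\min_j\gamma_j=\gamma. \tag{3.3}$$

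**Step 2: the phases of slow modes are Brownian.** The processes $Y^j_t=e^{\mu_jt}f_j(X_t)$ are martingales. On bounded time intervals, Claim 3.1 shows that:

- their predictable quadratic variations grow at bounded rate;
- their jumps tend to zero uniformly;
- $|Y^j_t|=e^{\gamma_jt}+o(1)$ uniformly.

By Aldous's tightness criterion, they converge jointly in law along a subsequence. The limits, also denoted $Y^j$, are continuous martingales in their joint filtration, and $|Y^j_t|=e^{\gamma_jt}$.

Write $Y^j_t=Y^j_0\exp(\gamma_jt+i\beta^j_t)$, with $\beta^j$ continuous and $\beta^j_0=0$. Itô's formula gives

$$dY^j_t/Y^j_t=i\,d\beta^j_t+\gamma_j\,dt-\tfrac12\,d\langle\beta^j\rangle_t .$$

The real part defines a continuous local martingale of finite variation, so it vanishes. The imaginary part shows that $\beta^j$ is a local martingale. By Lévy's theorem, $\beta^j$ is a Brownian motion with variance $2\gamma_j$ per unit time, independent of $(Y_0^1,\dots,Y_0^r)$.

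For $v\in\mathbb Z^r$, set $u_v=\prod_j(f_j/|f_j|)^{v_j}$. This function is flat, has modulus one, and has character $\chi_v=\prod_j\chi_j^{v_j}$. With $\boldsymbol\beta=(\beta^j)_j$ and $\boldsymbol\omega=(\omega_j)_j$, the convergence just proved gives

$$e^{i(v\cdot\boldsymbol\omega)t}\langle P_tu_v,u_v\rangle\longrightarrow\mathbf E\big[e^{iv\cdot\boldsymbol\beta_t}\big]. \tag{3.4}$$

**Step 3: the slow characters generate a copy of $\mathbb Z$.** By a diagonal argument, we may assume that each $\chi_v$ is either eventually trivial or eventually nontrivial. The vectors $v$ of the first kind form a subgroup $R\le\mathbb Z^r$.

**Claim 3.2.** *$\mathbb Z^r/R\cong\mathbb Z$.*

*Proof.* The quotient is nontrivial because $\chi_1$ is nontrivial.

It is torsion-free. Indeed, suppose that $kv\in R$ with $k\ge1$. By Claim 3.1(b), $u_v^k$ is uniformly close to a constant of modulus one. So each value of $u_v$ is close to one of the $k$th roots of that constant. Flatness and connectivity force the same root at every vertex. Thus $u_v$ has nonzero mean, its character is trivial, and $v\in R$.

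Suppose the quotient has rank at least two. Then there is a rank-two lattice $\Lambda\le\mathbb Z^r$ with $\Lambda\cap R=\{0\}$. For any finite set $I\subset\Lambda\setminus\{0\}$, the functions $u_v$, $v\in I$, are eventually orthonormal and of mean zero. Hence

$$H_t-1\ge\sum_{v\in I}|\langle P_tu_v,u_v\rangle|^2 .$$

With $c=\sum_j\gamma_j$, we have $|\mathbf Ee^{iv\cdot\boldsymbol\beta_t}|\ge1-\frac12\mathbf E(v\cdot\boldsymbol\beta_t)^2\ge1-c|v|^2t$. Lemma 2.1(b), (3.4) and Fatou's lemma give

$$1\ge\sum_{v\in I}\int_0^\infty(1-c|v|^2t)_+^2\,dt=\sum_{v\in I}\frac1{3c|v|^2}.$$

The last sum is unbounded as $I$ grows, a contradiction. ∎

**Step 4: one phase governs all the others.** Let $w\in\mathbb Z^r$ generate the quotient. Put $u=u_w$, $\omega=w\cdot\boldsymbol\omega$ and $\beta=w\cdot\boldsymbol\beta$. There are distinct nonzero integers $k_j$ such that the $j$th unit vector differs from $k_jw$ by an element of $R$.

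If $v\in R$, then $u_v$ is uniformly close to a constant, so (3.4) gives $|\mathbf Ee^{iv\cdot\boldsymbol\beta_t}|=1$ for every $t$. Then $e^{iv\cdot\boldsymbol\beta_t}$ is deterministic. By continuity, so is the martingale $v\cdot\boldsymbol\beta$, which therefore vanishes.

It follows that $\beta^j=k_j\beta$. So $\beta$ is a Brownian motion, with variance $2\gamma'$ say, and $\gamma_j=k_j^2\gamma'$. By (3.3), $\gamma'\le\gamma$.

We claim that some $k_j$ equals $1$. Otherwise $u$ is eventually orthogonal to every slow block, and $\|P_\eta u\|\le\eta+o(1)$. But (3.4) gives $|\langle P_\eta u,u\rangle|\to e^{-\gamma'\eta}>\eta$. This proves the claim, and (3.3) now yields $\gamma'=\gamma$.

The right side of (3.2) is thus at most $\sum_{k\in\mathbb Z}e^{-2k^2\gamma t}+2\eta$. The function $H^\infty$ was fixed before $\eta$, and $\eta$ can be arbitrarily small. Therefore

$$H_t^\infty\le\sum_{k\in\mathbb Z}e^{-2k^2\gamma t}\qquad(t>0). \tag{3.5}$$

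**Step 5: convergence.** Keep one value of $\eta$, with its subsequence, and put $b_t(x)=e^{i\omega t}u(x)$. For each $k\neq0$, the function $u^k$ eventually has mean zero, so $u(X_0)$ is asymptotically uniform. Steps 2 and 4 then give (C1).

By (3.4),

$$c_k:=\langle P_su^k,u^k\rangle=e^{-ik\omega s}\big(e^{-k^2\gamma s}+o(1)\big).$$

For fixed $K$, the functions $u(x)^k\overline{u(y)}^{\,k}$ with $|k|\le K$ are eventually orthonormal in $L^2(V^2)$. The $c_k$ are the coefficients of $h_s$ along them, so

$$\Big\|h_s-\sum_{|k|\le K}c_k\,u^k\otimes\bar u^k\Big\|^2=H_s-\sum_{|k|\le K}|c_k|^2 .$$

By (3.5), the limit of the right side is at most $\sum_{|k|>K}e^{-2k^2\gamma s}$. Since $b_t(x)\overline{b_{t+s}(y)}=e^{-i\omega s}u(x)\overline{u(y)}$, letting $K\to\infty$ proves (C2). It also shows that equality holds in (3.5). Fatou's lemma and Lemma 2.1(b) now give $\pi^2/(6\gamma)\le1$. ∎

### 3.4. Dense graphs: Proof of Theorem 3.1(iii)

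**Step 1: the slow functions almost form an algebra.** Let $0=\sigma_0<\sigma_1\le\cdots$ be the eigenvalues of $-(L+L^*)/2$, with real orthonormal eigenfunctions $\varphi_0=1,\varphi_1,\dots$. The one-step transition matrix has squared Hilbert–Schmidt norm $n/d$, so

$$\sum_i(1-\sigma_i/\mathsf m)^2\le n/d=O(1).$$

Only boundedly many $\sigma_i$ are therefore below $\mathsf m/2$, and $\mathsf m\to\infty$ by (3.1). Pass to a subsequence along which $\sigma_{r-1}=O(1)$ and $\sigma_r\to\infty$, for a fixed $r\ge1$.

Let $W$ be the span of $\varphi_0,\dots,\varphi_{r-1}$, and let $\Phi=(\varphi_0,\dots,\varphi_{r-1}):V\to\mathbb R^r$. Eventually $W$ is $\Gamma$-invariant, and so is its projection kernel $\Phi(x)\cdot\Phi(y)$. Hence, for every $x$,

$$|\Phi(x)|^2=r,\qquad\sum_yq(x,y)|\Phi(x)-\Phi(y)|^2=2\sum_{i<r}\sigma_i=O(1). \tag{3.6}$$

Any function $f$ satisfies $\operatorname{dist}(f,W)^2\le\mathcal E(f)/\sigma_r$. The products $\varphi_i\varphi_j$ with $i,j<r$ have bounded energy, so they lie within $o(1)$ of $W$.

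**Step 2: the graph splits into $r$ blocks.** Let $\lambda$ be a subsequential limit of the law of $\Phi(X_0)$. In $L^2(\lambda)$ the $r$ coordinate functions are orthonormal. Their span contains the constants and is closed under products. Polynomials are dense, so $\dim L^2(\lambda)=r$, and the support $S$ of $\lambda$ has exactly $r$ points.

The square matrix $(\sqrt{\lambda(z)}\,z_i)_{z\in S,\,i<r}$ has orthonormal columns, hence orthonormal rows. So the points of $S$ are mutually orthogonal, with length $\sqrt r$ and mass $1/r$.

For $\varepsilon>0$, the fraction of vertices $y$ with $|\Phi(y)-\Phi(x)|\le\varepsilon$ does not depend on $x$. Taking $\Phi(x)$ near $S$ shows that it is eventually at least $1/(2r)$. On the other hand, the fraction of $y$ with $\operatorname{dist}(\Phi(y),S)>\varepsilon$ tends to zero. Thus $\max_x\operatorname{dist}(\Phi(x),S)\to0$.

Let $b(x)$ be the point of $S$ nearest to $\Phi(x)$. Eventually $b(x)=b(y)$ if and only if $|\Phi(x)-\Phi(y)|<1$. So $\Gamma$ permutes the fibers of $b$ transitively. Moreover, (3.6) gives (C3).

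**Step 3: convergence.** Let $\Pi$ be the orthogonal projection onto functions of $b$. Steps 1 and 2 and (C3) give

$$\|(I-\Pi)f\|\le o(1)\big(\|f\|+\mathcal E(f)^{1/2}\big),\qquad\|(P_\delta-I)\Pi\|=O(\delta),$$

uniformly in $f$ and $\delta$. If $\|f\|=1$, then $\int_0^\infty2\mathcal E(P_sf)\,ds\le1$. So for $0<\delta<t$, some $s\in[t-\delta,t]$ has $\mathcal E(P_sf)\le1/(2\delta)$. Writing $P_tf=P_{t-s}P_sf$ yields $\|(I-\Pi)P_t\|\le o(1)+O(\delta)$.

Hence $\|(I-\Pi)P_t\|\to0$ for each $t>0$. The same holds for $P_t^*$, since the reversed graph has the same $\Phi$. As $H_{t/2}$ is bounded, the factorization $P_t=P_{t/2}P_{t/2}$ gives

$$\|P_t-\Pi P_t\Pi\|_{\rm HS}\to0. \tag{3.7}$$

The operators $\Pi P_t\Pi$ are stochastic matrices on $S$. They are uniformly Lipschitz in $t$ and invariant under a transitive group of permutations of $S$, which we may take to be fixed. Along a subsequence they converge, and by (3.7) the limit is a transitive Markov semigroup. It is irreducible because $H^S_t=\lim H_t\le1+1/t$.

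Now (3.7) gives (C2) and convergence of finite-dimensional distributions. Condition (C3) gives tightness, hence (C1).

It remains to check that $\theta_S<1$. This is clear if $r=1$. If $r\ge2$, some edge joins two fibers, so (C3) gives $\mathsf m=O(d)=O(n)$. The event that neither walker moves shows that $H_t\ge ne^{-2\mathsf mt}$. Hence there is $c>0$ with $\liminf A_\varepsilon\ge c$ for all $\varepsilon>0$. By Lemma 2.1(b),

$$\int_\varepsilon^\infty(H_t-1)\,dt=1+\varepsilon-A_\varepsilon, \tag{3.8}$$

and Fatou's lemma gives $\theta_S\le1-c$. ∎

## 4. Meeting times of several walks

In this section the chains converge to a limit space $S$. We write $a=1-\theta_S$, and define $T_{ij}$ by (1.2) with $\theta=\theta_S$.

**Theorem 4.1.** *For each $k$, the array $(M_{ij})_{i<j\le k}$ converges in law to $(T_{ij})_{i<j\le k}$. The entries of the limit are almost surely distinct.*

### 4.1. Technical estimates

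**Lemma 4.1.** *For $\varepsilon>0$ and $t\ge0$:*

(a) *$H_\varepsilon(x,y)-H^S_\varepsilon(b_t(x),b_t(y))\to0$ in $L^2(V^2)$;*

(b) *$A_\varepsilon\to a+\int_0^\varepsilon H^S_s\,ds$;*

(c) *$\lim_{\delta\downarrow0}\limsup F(\delta)=0$.*

*Proof.* The function $H_\varepsilon(x,y)$ is the kernel of $P_\varepsilon P_\varepsilon^*$. Part (a) follows from (C2), since $h^S_\varepsilon$ is continuous and each $b_s(X_0)$ is asymptotically uniform. For the same reasons, $H_s\to H^S_s$ for $s>0$. Part (b) then follows from (3.8) and dominated convergence.

By Lemma 2.1(c),

$$\limsup F(\delta)\le \frac{2\delta}{a+\int_0^\delta H^S_s\,ds}.$$

This tends to zero with $\delta$ if $a>0$. If $a=0$, then $S$ is a circle and $H^S_s\to\infty$ as $s\downarrow0$, so it again tends to zero. ∎

Since $\mathbf E[M_e]=1$, we may pass to a subsequence along which the paths $b_t(X^i_t)$ and the times $M_e$ converge jointly in law. Call the limits $\mathbf B=(B^1,\dots,B^k)$ and $M^\infty_e$. The $B^i$ are independent stationary copies of $B$. It suffices to identify the law of $(M_e^\infty)_e$.

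**Lemma 4.2.** *Almost surely, the $M_e^\infty$ are positive and distinct, and none of them is a jump time of $\mathbf B$.*

*Proof.* Positivity and distinctness follow from Lemmas 2.2 and 4.1(c).

For the last assertion we may assume that $S$ is finite. Let $c$ bound the rates in (C3). Fix a walker $l$. Consider the event that $M_e<t$ and $b(X^l)$ jumps at some time at distance less than $\delta$ from $M_e$.

Jumps after $M_e$ contribute probability at most $c\delta$. For the others, apply Lemma 2.2 at each jump time of $b(X^l)$, with $j\in e\setminus\{l\}$. They contribute at most $ctF(\delta)$. The event is open in the product topology, so its probability for the limit is at most $c\delta+ct\limsup F(\delta)$. Let $\delta\downarrow0$, and then $t\to\infty$. ∎

### 4.2. The compensator of a meeting time

Let $(\mathcal G_t)$ be the usual augmentation of the filtration generated by $\mathbf B_t$ and the indicators $\mathbf 1\{M_e^\infty\le t\}$.

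**Lemma 4.3.** *The process $\mathbf B$ is Markov with respect to $(\mathcal G_t)$. For each pair $e$, the process*

$$a\,\mathbf 1\{M^\infty_e\le t\}-\ell^e_{t\wedge M_e^\infty}$$

*is a $(\mathcal G_t)$-martingale.*

*Proof.* By right continuity, it is enough to use times that are not atoms of the law of any $M^\infty_{e'}$. Fix such times $s<t$. Let $\Psi^\infty$ be a continuous function, bounded by $1$, of the values of $\mathbf B$ and of the indicators at finitely many such times in $[0,s]$. Let $\Psi$ be the same function of the projected walks and their meeting indicators.

For continuous $\psi$ on $S$, condition (C2) gives

$$\mathbf E_x[\psi(b_t(X_{t-s}))]-\mathbf E_{b_s(x)}[\psi(B_{t-s})]\to0\quad\text{in }L^2(V).$$

Passing to the limit in $\mathbf E[\Psi\prod_i\psi_i(b_t(X^i_t))]$ proves the Markov property.

Now let $e=\{i,j\}$ and $Z=(X^i,X^j)$. Put $g_\varepsilon(x,y)=\int_0^\varepsilon H_u(x,y)\,du$. This function is nonnegative, has average $\varepsilon$, and equals $A_\varepsilon$ on the diagonal. Off the diagonal, $L^{(2)}g_\varepsilon(x,y)=H_\varepsilon(x,y)$. Stopping at $M_e$ shows that

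$$A_\varepsilon\mathbf 1\{M_e\le t\}+g_\varepsilon(Z_t)\mathbf 1\{M_e>t\}-\int_0^{t\wedge M_e}H_\varepsilon(Z_u)\,du$$

is a martingale in the filtration of all $k$ walks. By stationarity, the middle term has $L^1$ norm at most $\varepsilon$. Therefore

$$\Big|\mathbf E\Big[\Psi\Big(A_\varepsilon\mathbf 1\{s<M_e\le t\}-\int_{s\wedge M_e}^{t\wedge M_e}H_\varepsilon(Z_u)\,du\Big)\Big]\Big|\le2\varepsilon .$$

By Lemma 4.1(a), stationarity and bounded convergence, we may replace $H_\varepsilon(Z_u)$ by $H_\varepsilon^S(b_u(X^i_u),b_u(X^j_u))$ at a cost $o(1)$. Take the limit along the sequence. Then let $\varepsilon\downarrow0$, using Lemma 4.1(b) and (2.1). We obtain

$$\mathbf E\Big[\Psi^\infty\Big(a\mathbf 1\{s<M^\infty_e\le t\}-\ell^e_{t\wedge M^\infty_e}+\ell^e_{s\wedge M^\infty_e}\Big)\Big]=0. \qquad ∎$$

### 4.3. Proof of Theorem 4.1

Suppose first that $a=0$, so that $S$ is a circle. Then $T_e$ is the first collision time of the two Brownian motions. By Lemma 4.3, $\ell^e_{M_e^\infty}=0$, so $M^\infty_e\le T_e$. Conversely, the two projected walks coincide at time $M_e$, and their limits are continuous. So the limits coincide at time $M_e^\infty$, which gives $M_e^\infty\ge T_e$.

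Suppose now that $a>0$. We use the standard exponential martingales of point processes. Fix times $t_e\ge0$, and define

$$v(t,\mathbf z)=\mathbf E_{\mathbf z}\exp\Big(-\frac1a\sum_e\ell^e_{(t_e-t)_+}\Big),\qquad Y_t=v(t,\mathbf B_t)\exp\Big(-\frac1a\sum_e\ell^e_{t\wedge t_e}\Big).$$

By the Markov property, $Y$ is a $(\mathcal G_t)$-martingale. The function $v$ is continuous (on the circle, by joint continuity of local time). So $Y$ jumps only when $\mathbf B$ does. Next put

$$Z^e_t=\mathbf 1\{M_e^\infty>t\wedge t_e\}\exp(\ell^e_{t\wedge t_e}/a).$$

Up to time $t_e$ this solves $dZ^e_t=-a^{-1}Z^e_{t-}\,d\mathcal M^e_t$, where $\mathcal M^e$ is the martingale in Lemma 4.3. Hence $Z^e$ is a local martingale of finite variation, with $Z_0^e=1$.

By Lemma 4.2, no two of the processes $Y$ and $(Z^e)_e$ jump together. Integration by parts shows that their product,

$$v(t,\mathbf B_t)\prod_e\mathbf 1\{M^\infty_e>t\wedge t_e\},$$

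is a local martingale. It is bounded, so its means at times $0$ and $\max_et_e$ agree:

$$\mathbf P(M_e^\infty>t_e\text{ for all }e)=\mathbf E\exp\Big(-\frac1a\sum_e\ell^e_{t_e}\Big)=\mathbf P(T_e>t_e\text{ for all }e).$$

This identifies the limit. Distinctness is part of Lemma 4.2. ∎

## 5. Coalescing random walks: The big bang

The estimates of this section hold for every transitive chain.

### 5.1. Definitions

Give each ordered pair $(x,y)$ an independent Poisson clock of rate $q(x,y)$. When it rings, any particle at $x$ moves to $y$. Let $\phi_{s,t}(x)$ be the position at time $t$ of a particle that is at $x$ at time $s$. The number of particles in the full system is $N_t=|\phi_{0,t}(V)|$. Write $\bar N_t=\mathbf E[N_t]$.

Take independent uniform points $x_1,\dots,x_k$, and let $N^k_t=|\phi_{0,t}(\{x_1,\dots,x_k\})|$. Let $\mathsf C^k_p\le\mathsf C_p$ be the first time at which $N_t^k\le p$.

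This smaller system can also be built from $k$ independent walks, by removing a walker when it meets a surviving walker of lower index [16, Section 5.1]. Two surviving walkers have never met before. So the removal times are given by (1.3), with $M_{ij}$ in place of $T_{ij}$.

### 5.2. Finitely many walkers suffice

Let $\mathcal P_t$ be the partition of $V$ into the fibers of $\phi_{0,t}$. The set $\phi_{0,s}(V)$ contains each vertex with probability $\bar N_s/n$, and is independent of $\phi_{s,s+t}$. The number $N_{s+t}$ counts the fibers of $\phi_{s,s+t}$ that meet this set. A union bound within each fiber gives

$$\bar N_{s+t}\le\mathbf E\sum_{A\in\mathcal P_t}\min\{1,K|A|/n\}\qquad\text{whenever }K\ge\bar N_s. \tag{5.1}$$

The next proof bounds the density through cluster sizes, an idea that goes back to Bramson and Griffeath [5]. For symmetric rates, the order of $\bar N_t$ is determined in [11].

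**Lemma 5.1.** *We have $\bar N_t\le248/t$ for $0<t\le1$. Moreover, for $t\ge1$,*

$$1-F(t)\le\mathbf P(\mathsf C>t)\le248\,(1-F(t-1)). \tag{5.2}$$

*Proof.* Let $W=|A|/n$, where $A$ is the block of $\mathcal P_t$ that contains $x_1$. The right side of (5.1) equals $\mathbf E\min\{K,1/W\}$. We have $\mathbf E[W]=F(t)$. By Lemma 2.2,

$$\mathbf E[W^2]=\mathbf P(N^3_t=1)\le\mathbf P(M_{12}\le t,\ M_{13}\wedge M_{23}\le t)\le4F(t)^2 .$$

The Paley–Zygmund inequality gives $\mathbf P(W\ge F(t)/2)\ge1/16$.

Let $K\ge8$ and $t=8/K$. Then $F(t)\ge t/2=4/K$, so $1/W\le K/2$ with probability at least $1/16$. Thus

$$\bar N_s\le K\quad\Longrightarrow\quad\bar N_{s+8/K}\le\tfrac{31}{32}K .$$

Apply this to the levels $K(32/31)^j$, starting from one that exceeds $n$. The mean falls to at most $K$ within time $\sum_{j\ge1}(8/K)(31/32)^j=248/K$. This proves the first assertion.

The lower bound in (5.2) holds because $\mathsf C\ge\mathsf C_1^2$. For the upper bound, suppose that $\mathsf C>t$. Then some $x\in\phi_{0,1}(V)$ has $\phi_{1,t}(x)\ne\phi_{1,t}(x_1)$. The expected number of such $x$ is $\bar N_1(1-F(t-1))$. ∎

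**Lemma 5.2.** *There is a universal $c$ such that $\mathbf E[\sup_p(\mathsf C_p-\mathsf C_p^k)]\le c\,k^{-1/4}$ for all $k\ge1$.*

*Proof.* Let $\delta=k^{-1/2}$ and $K=248/\delta$, so that $K\ge\bar N_\delta$. By concavity, for $0\le w\le1$,

$$1-(1-w)^k\ge1-e^{-kw}\ge(1-e^{-k/K})\min\{1,Kw\}.$$

Sum this over the blocks of $\mathcal P_t$, with $w=|A|/n$, and use (5.1). We get $\mathbf E[N_t^k]\ge(1-e^{-k/K})\bar N_{t+\delta}$. Hence

$$\mathbf P(N_t\ne N^k_t)\le\bar N_t-\bar N_{t+\delta}+e^{-k/K}\bar N_t .$$

For every $p$, the two counts differ throughout $[\mathsf C^k_p,\mathsf C_p)$, and they agree after time $\mathsf C$. Integrate the last bound over $[s,k]$, with $s=k^{-1/4}$, to obtain

$$\mathbf E\Big[\sup_p(\mathsf C_p-\mathsf C^k_p)\Big]\le s+\bar N_s\big(\delta+ke^{-k/K}\big)+\int_k^\infty\mathbf P(\mathsf C>t)\,dt .$$

Lemma 5.1 and the exponential decay of $1-F$ bound the right side by $ck^{-1/4}$. ∎

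## 6. Proofs of the main theorems

### 6.1. Convergence of the coalescence times

For a circle $S$, we write $\mathsf C^S_p$ for $\mathsf C_p^{\theta_S}$. The one-point space gives $\mathsf C^S_p=\mathsf C^0_p$.

**Proposition 6.1.** *If transitive chains converge to a limit space $S$, then $\sup_pd_W(\mathsf C_p,\mathsf C^S_p)\to0$.*

*Proof.* Define $\mathsf C^{S,k}_p$ using only the first $k$ particles of the limit system. It increases to $\mathsf C^S_p$ as $k\to\infty$.

The map (1.3) is continuous at arrays with distinct entries. So Theorem 4.1 gives $\mathsf C_p^k\to\mathsf C_p^{S,k}$ in law, for each $k$ and $p$. By (5.2) these variables are uniformly integrable, and the convergence holds in $d_W$. Both variables vanish for $p\ge k$, so it is uniform in $p$.

In particular the means converge. Lemma 5.2 then gives $\mathbf E[\mathsf C^{S,k'}_p-\mathsf C_p^{S,k}]\le ck^{-1/4}$ for all $k'>k$. By monotone convergence, the same bound holds for $\mathbf E[\mathsf C_p^S-\mathsf C_p^{S,k}]$. The triangle inequality yields

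$$\limsup\ \sup_pd_W(\mathsf C_p,\mathsf C_p^S)\le2ck^{-1/4},$$

and $k$ is arbitrary. ∎

*Proof of Theorem 1.2.* Combine Theorem 3.1(iii) with Proposition 6.1. ∎

### 6.2. Telling the limits apart

By Lemma 2.1, the measures $(H_t-1)\,dt$ are probability measures with uniformly exponential tails.

**Lemma 6.1.** *Suppose that, along a sequence of transitive chains, $\mathsf C$ converges in law to $\mathsf C^\infty$ and $(H_t-1)\,dt$ converges to the law of a random variable $D$. Then*

$$\kappa:=\sup\{s\ge0:\mathbf E[e^{s\mathsf C^\infty}]<\infty\}=\sup\{s\ge0:s\,\mathbf E[e^{sD}]<1\}.$$

*Proof.* By Lemma 2.1(d), $M$ converges in law to some $M^\infty$ with $\mathbf E[e^{-sM^\infty}]=(1+s\mathbf E[e^{-sD}])^{-1}$ for $s>0$. Both $M^\infty$ and $D$ have an exponential moment. By analytic continuation,

$$\mathbf E[e^{sM^\infty}]=\sum_{j\ge0}\big(s\,\mathbf E[e^{sD}]\big)^j$$

for $s$ near $0$. Both sides are power series with nonnegative coefficients, so they agree in $[0,\infty]$ for every $s\ge0$. Finally, (5.2) shows that $\mathsf C^\infty$ and $M^\infty$ have the same finite exponential moments. ∎

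*Proof of Theorem 1.3.* Sufficiency follows from Theorem 3.1(i) and Proposition 6.1.

Conversely, suppose that $\mathsf C$ converges to the law (1.1), which has $\kappa=1$. Suppose also that $t_{\rm rel}/\mathsf m\ge c>0$ along a subsequence. Then $H_t-1\ge e^{-2t/c}$, so any subsequential limit $D$ is positive with positive probability. Hence $s\mathbf E[e^{sD}]>1$ for some $s<1$. Lemma 6.1 gives $\kappa<1$, a contradiction. ∎

### 6.3. The sparse case

*Proof of Theorem 1.1 and Corollary 1.1.* We first show that, for transitive graphs,

$$d/n\to0\ \text{ and }\ \theta(G)\to\theta\quad\Longrightarrow\quad\sup_pd_W(\mathsf C_p,\mathsf C^\theta_p)\to0. \tag{6.1}$$

Any subsequence has a further subsequence with $\mathsf m/t_{\rm rel}\to\gamma\le\infty$. If $\gamma=\infty$, then $\theta=0$ and Theorem 3.1(i) applies. Otherwise Theorem 3.1(ii) applies, and it gives $\gamma\ge\pi^2/6$, so that $\theta=\pi^2/(6\gamma)$. In both cases Proposition 6.1 gives the required convergence along a subsequence. This proves (6.1).

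*Every $\theta$ occurs.* On the torus of Corollary 1.1, the eigenvalues of $-Q$ are

$$\lambda_{k,l}=1-\tfrac12\cos(2\pi k/n_1)-\tfrac12\cos(2\pi l/n_2).$$

Thus $t_{\rm rel}\sim n_1^2/\pi^2$. By Lemma 2.1(b), $2\mathsf m=\sum_{(k,l)\ne(0,0)}1/\lambda_{k,l}$. The terms with $l=0$ add up to $(n_1^2-1)/3$. For $0<|l|\le n_2/2$, define $\alpha>0$ by $\cosh\alpha=2-\cos(2\pi l/n_2)$. The standard formula for the resolvent of a cycle gives

$$\sum_k\frac1{\lambda_{k,l}}=\frac{2n_1\coth(n_1\alpha/2)}{\sinh\alpha}=\frac{n_1n_2}{\pi|l|}\Big(1+O\big(l^2/n_2^2+e^{-c'|l|}\big)\Big),$$

with $c'>0$ universal. Therefore

$$\mathsf m=\frac{n_1^2}6+\frac{n_1n_2\ln n_2}\pi+O(n_1n_2),\qquad\theta(G)=\Big(1+\frac{6\,n_2\ln n_2}{\pi n_1}\Big)^{-1}+o(1).$$

With (6.1), this proves Corollary 1.1. It also shows that every $\theta\in[0,1]$ arises from graphs of degree four.

*Continuity and uniformity.* Let $\theta_j\to\theta$. Choose tori $G_j$ with at least $j$ vertices such that $|\theta(G_j)-\theta_j|\le1/j$ and $\sup_pd_W(\mathsf C_p,\mathsf C_p^{\theta_j})\le1/j$. Applying (6.1) to $(G_j)$ gives

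$$\sup_pd_W(\mathsf C_p^{\theta_j},\mathsf C_p^\theta)\to0 .$$

If the first assertion of Theorem 1.1 failed, there would be counterexamples with $d/n\to0$ and $\theta(G)$ convergent. This would contradict (6.1) and the continuity just proved.

*Injectivity.* Let $\kappa(\theta)$ be the exponent of Lemma 6.1 for $\mathsf C_1^\theta$. We know that $\kappa(0)=1$. For $\theta>0$, Lemma 4.1(b) shows that $D$ has law $(1-\theta)\delta_0+(H^S_t-1)\,dt$. With $\gamma=\pi^2/(6\theta)$, this gives

$$\mathbf E[e^{sD}]=1+\sum_{k\ne0}\frac{s}{2k^2\gamma\,(2k^2\gamma-s)}\qquad(0<s<2\gamma).$$

The right side exceeds $1$, is continuous and strictly increasing in both $s$ and $\theta$, and diverges as $s\uparrow2\gamma$. So $\kappa(\theta)$, the root of $s\mathbf E[e^{sD}]=1$, is less than $1$ and strictly decreasing in $\theta$. Distinct values of $\theta$ therefore give distinct laws. ∎

## 7. Final remarks

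- The proof of Theorem 3.1(ii) shows that $H_t\to\sum_ke^{-2k^2\gamma t}$. For undirected transitive graphs with $d=o(n)$, this is a rigidity statement. If $t_{\rm rel}$ is comparable to $\mathsf m$, the nonzero eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of $-Q$ satisfy $\lambda_j/\lambda_1\to\lceil j/2\rceil^2$, as on a cycle.

- That proof uses sparsity only through the divergence of the smallest positive rate of $L$. The approximation in Theorem 1.1 therefore holds for all transitive chains with this property. We have not classified the limits of transitive chains with arbitrarily small rates.

- Unlike the mean field bounds of [16], our arguments rely on compactness and give no rate of convergence. We also have not determined which finite limit spaces arise in Theorem 1.2.
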